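\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\lam{\lambda}
\newcommand\RR{\mathbb R}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}
\newcommand\Id{\mathrm{Id}}
\newcommand\diag{\operatorname{diag}}
\newcommand\BB{\mathcal B}
\newcommand\EE{\mathcal E}
\newcommand\LL{\mathcal L}
\newcommand\QQ{\mathcal Q}
\newcommand\sB{\mathsf B}
\newcommand\sS{\mathsf S}
\newcommand\sL{\mathsf L}
\newcommand\hatr{\widehat r}
\newcommand\bLam{\underline\Lambda}
\newcommand\Lamb{\overline\Lambda}

\begin{document}

\title{The self-similar viscous Riemann problem.\\ Stable and physical diffusion, uniqueness, and the optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

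\begin{abstract}
We study the self-similar regularization $E(u)\,\del_t u+A(u)\,\del_x u=\eps\,t\,\del_x(B(u)\,\del_x u)$ of a strictly hyperbolic system with small Riemann data. The diffusion matrix is either any strictly stable matrix in the sense of Majda and Pego, or a degenerate matrix of Kawashima--Shizuta type, as in the Navier--Stokes--Fourier equations. Neither conservation form nor genuine non-linearity is assumed. We prove that there is exactly one small self-similar solution. Uniformly in $\eps$, it has bounded variation and depends Lipschitz continuously in $L^1$ on the data. The whole family converges in $L^1$ at the rate $\sqrt\eps$, which is optimal. For conservation laws, the shocks of the limit satisfy Liu's condition.
\end{abstract}

\section{Introduction}

This paper concerns the Riemann problem
\be\label{hyp}
E(u)\,\del_t u+A(u)\,\del_x u=0,\qquad u(0,x)=u_l\ \ (x<0),\quad u(0,x)=u_r\ \ (x>0),
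\ee
and its self-similar regularization
\be\label{reg}
E(u)\,\del_t u+A(u)\,\del_x u=\eps\,t\,\del_x\bigl(B(u)\,\del_x u\bigr),\qquad \eps>0.
\ee
The real $N\times N$ matrices $E,A,B$ are smooth near $u=0$, and $E$ is invertible. The usual choice is $E=\Id$; a general $E$ accommodates entropy variables. Set $S(u,y):=A(u)-yE(u)$. We assume {\sl strict hyperbolicity}: $\det S(u,\cdot)$ has $N$ real roots $\lam_1(u)<\ldots<\lam_N(u)$. The corresponding left and right null vectors $l_j(u),r_j(u)$ are normalized by $l_jEr_j=1$. Written without an argument, $\lam_j,l_j,r_j$ are evaluated at $u=0$.

We require one of two classical conditions, due respectively to Majda and Pego \cite{MP} and to Kawashima and Shizuta \cite{KS}.
\begin{itemize}
\item[(MP)] There is $c>0$ such that, for $\xi\in\RR$, all roots of $\det\bigl(\lam E(0)+i\xi A(0)+\xi^2B(0)\bigr)=0$ satisfy $\operatorname{Re}\lam\le-c\,\xi^2$.
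\item[(KS)] The matrices $E(u),A(u),B(u)$ are symmetric, $E(u)>0$, $B(u)=\diag(0,b(u))$ with $b(u)>0$, and $B(0)r_j\ne0$ for all $j$.
\end{itemize}
When $E=\Id$, condition (MP) holds as soon as $PB(0)$ has a positive definite symmetric part for some symmetrizer $P>0$ of $A(0)$. In particular it holds for $B$ close to the identity.

The method (\ref{reg}) goes back to Kalashnikov, Tupciev and Dafermos; see \cite{D1} and \cite[Section 9.8]{D2}. For general systems, uniform variation bounds were obtained by Tzavaras \cite{T2} and by LeFloch and Tzavaras \cite{LT} when $B=\Id$. The closest work is that of Joseph and LeFloch \cite{JL1}, who treated $|B-\Id|\ll1$. Degenerate diffusion has been handled, even for large data, in particular systems of two equations \cite{T1,An,JL2,LP}. Uniqueness of the viscous solution is known for scalar equations \cite{So}. Riemann solvers associated with general diffusion matrices were constructed and compared in \cite{Bi,CS}, where convergence of the viscous solutions is not proved. For the regularization without the factor $t$, variation bounds are available when $B=\Id$ \cite{BB} and for matrices commuting with $A$ \cite{HJ}.

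Here we replace the hypothesis $|B-\Id|\ll1$ by (MP) or (KS). We also strengthen the conclusion to uniqueness, uniform Lipschitz dependence, and a sharp error estimate. To our knowledge, these three properties are new for general systems even when $B=\Id$.

\section{Main results}

A solution of (\ref{reg}) with Riemann data which depends only on $y=x/t$ satisfies
\be\label{ode}
\eps\,\bigl(B(u)\,u'\bigr)'=S(u,y)\,u',\qquad u(-\infty)=u_l,\quad u(+\infty)=u_r.
\ee
We write $\BB_\delta$ for the open ball of radius $\delta$ about the origin.

\begin{theorem}\label{main}
Let (\ref{hyp}) be strictly hyperbolic, and assume {\rm(MP)} or {\rm(KS)}. There are positive constants $\delta_0,\delta_1,\eps_0,L,C_0$ such that the following holds for all $u_l,u_r\in\BB_{\delta_1}$ and $0<\eps<\eps_0$.
\begin{enumerate}
\item Problem (\ref{ode}) has exactly one solution $u_\eps\in H^3_{\rm loc}(\RR)$ with $\sup(|u_\eps|+\eps|u_\eps'|)\le\delta_0$, and
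\be\label{TV}
TV(u_\eps)+\eps\sup|u_\eps'|\le C_0\,|u_r-u_l|.
\ee
Under {\rm(MP)}, $u_\eps$ is smooth and is the only solution with $\sup|u_\eps|\le\delta_0$.
\item If $\tilde u_\eps$ is the solution with data $\tilde u_l,\tilde u_r\in\BB_{\delta_1}$, then
\be\label{Lip}
\|u_\eps-\tilde u_\eps\|_{L^1(-L,L)}+\sup_{|y|\ge L}|u_\eps-\tilde u_\eps|\le C_0\bigl(|u_l-\tilde u_l|+|u_r-\tilde u_r|\bigr).
\ee
\item There is a function $u$, with $TV(u)\le C_0|u_r-u_l|$, such that
\be\label{rate}
\|u_\eps-u\|_{L^1(\RR)}\le C_0\,\sqrt\eps\;|u_r-u_l|.
\ee
\end{enumerate}
\end{theorem}

The next statement describes the limit. Let $[\bLam_j,\Lamb_j]$ be the range of $\lam_j(\cdot)$ on $\overline\BB_{\delta_0}$.

\begin{theorem}\label{limit}
The function $u$ is locally constant outside $\bigcup_j[\bLam_j,\Lamb_j]$, and equals $u_l$ for $y<\bLam_1$ and $u_r$ for $y>\Lamb_N$. If $E=Dg$ and $A=Df$, then $u(x/t)$ is a weak solution of $\del_tg(u)+\del_xf(u)=0$ with the following properties.
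\begin{enumerate}
\item If $D\mathcal U=\psi^TE$ and $D\mathcal F=\psi^TA$ for a smooth $\psi(u)$ such that $D\psi^TB\ge0$ as a quadratic form, then $\del_t\,\mathcal U(u)+\del_x\mathcal F(u)\le0$.
\item Each jump from $u_-$ to $u_+$ satisfies Liu's condition. That is, its speed does not exceed the Rankine--Hugoniot speed of $(u_-,w)$, for any $w$ between $u_-$ and $u_+$ on the Hugoniot curve of $u_-$.
\end{enumerate}
\end{theorem}

A weak solution of small variation whose jumps satisfy Liu's condition is determined by its initial data \cite{Bi,BD}. Thus, for conservation laws, $u$ is the standard Riemann solution and does not depend on $B$. This fact is not used below.

The rest of the section contains the proofs. We first show that, near each $\lam_j$, the derivative $u_\eps'$ is essentially a multiple of a single wave measure, in the spirit of \cite{T2,JL1}. Instead of diagonalizing the system, we obtain this from a Harnack-type inequality. In the degenerate case that inequality rests on an energy estimate of Kawashima type; see \cite{MTZ} for the use of such estimates on shock profiles. We then estimate the linearization of (\ref{ode}) by splitting a variation into a shift of the waves and a remainder, an idea borrowed from the $L^1$ stability theory \cite{Br,BB}. A covering argument concludes.

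\subsection{Notation and the far field}

Under (MP) we set $\beta:=\Id$. Letting $\xi\to0$ in (MP) gives $l_jB(0)r_j>0$. Letting $\xi\to\infty$ shows that the eigenvalues of $E(0)^{-1}B(0)$ have positive real parts. Taking $\lam=-i\xi\sigma$ gives
\be\label{symbol}
\det\bigl(i\xi B(0)-S(0,\sigma)\bigr)\ne0\qquad(\sigma\in\RR,\ \xi\in\RR\setminus\{0\}).
\ee
Under (KS) we add an artificial viscosity, to be removed in Section~\ref{s:proof}. Until then,
$$
B(u):=\diag(\nu\,\Id,b(u)),\qquad \beta:=\diag(\sqrt\nu\,\Id,\Id),\qquad 0<\nu\le1,
$$
and vectors are split accordingly as $v=(v^1,v^2)$. {\sl All constants are independent of $\nu$.} In both cases $B$ is invertible, $B=\beta\widetilde B\beta$ with $\widetilde B$ bounded, $DB=\beta\,DB$, and $B^{-1}DB$ is bounded. Moreover $l_jB(0)r_j\ge c>0$, and we put $\hatr_j:=r_j/(l_jB(0)r_j)$.

We use small parameters $\rho\gg\delta\gg\eps_0>\eps$, chosen in this order. The constants $C,c$ depend only on the system. The constants $C_\rho,c_\rho$ may depend on $\rho$, and $C_\eps$ on $\rho$ and $\eps$.

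Let $s=y/\eps$. A {\sl profile} is a function $U(s)$ on $\RR$ such that, with $V:=U_s$, $B=B(U)$ and $S=S(U,\eps s)$,
\be\label{profile}
\LL V:=(BV)_s-SV=\beta G,\qquad \sup\bigl(|U|+|V|\bigr)<\delta .
\ee
The source $G$ is needed only for uniqueness under (KS). Its size $\eta:=\|e^{\langle s\rangle}G\|_{H^1(\RR)}$, where $\langle s\rangle=\sqrt{1+s^2}$, is assumed to lie below a threshold depending on $\rho$ and $\eps$. In particular $\eta\le\eps$.

\begin{lemma}\label{far}
There is $L>1+\max_j|\lam_j|$ with the following property. If $s_0\ge L/\eps$, and if $|U|+|V|<\delta$ and $\LL q=F$ on $[s_0,s_1]$, then on this interval
$$
\sup e^{2(s-s_0)}|\beta q|^2+\int e^{2(s-s_0)}\eps s\,|q|^2\le C|\beta q(s_0)|^2+C\int e^{2(s-s_0)}\frac{|F|^2}{\eps s},
$$
and $\sup|q|\le C\bigl(|q(s_0)|+\sup|\beta q|+\sup|F|\bigr)$. The symmetric statement holds for $s\le-L/\eps$.
\end{lemma}

\begin{proof}
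Under (KS) let $H=q\cdot Bq$, so that $H_s=2q\cdot(Sq+F)-q\cdot B_sq$. Under (MP) let $H=Bq\cdot PBq$, where $P>0$ is a symmetric matrix such that $PE(0)B(0)^{-1}$ has a positive definite symmetric part. In both cases $H$ is comparable to $|\beta q|^2$ and, for $L$ large,
\be\label{lyap}
H_s\le-c\,\eps s\,|q|^2+C|q||F|.
\ee
Multiplying by $e^{2(s-s_0)}$ and integrating gives the first bound. The second is trivial under (MP). Under (KS) we have $\nu q^1_s=S_{11}q^1+S_{12}q^2+F^1$, with $S_{11}\le-c\,\eps s$ and $|S_{12}|\le C\eps s$. So $|q^1|$ decreases wherever it exceeds $C(|q^2|+|F|)$.
\end{proof}

In particular every profile has limits $u_l,u_r$ at $\mp\infty$.

The intervals $J_n=[n,n+1]$, $n\in\mathbb Z$, are called {\sl cells}. We write $|v|_n$ and $|v|_{n,1}$ for the norms of $L^2(J_n)$ and $H^1(J_n)$, and $\|\cdot\|$ for that of $L^2(\RR)$. If an interval $I$ is a union of cells, $\sum_I$ is the sum over its cells and $\sum_{\del I}$ the sum over its two end cells. Source terms are split as
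$$
F=F_1+\beta F_0,\qquad [F]_n:=|F_1|_{n,1}+|F_0|_n .
$$
Terms having $\beta$, $B$, or a derivative of $B$ as a left factor are always placed in $\beta F_0$.

\subsection{Local linear estimates}

We say that an operator $\sL v=(\sB v)_s-\sS v$ is {\sl $\kappa$-close to $\sigma$} on an interval $I$ if
$$
|\sB-B(0)|+|\sS-S(0,\sigma)|+|\sB_s|+|\sS_s|\le\kappa\quad\text{on }I.
$$
Under (KS) we also require $\sB,\sS$ to be symmetric, with $\sB=\diag(\nu\,\Id,\ast)$. The next two lemmas hold for $\nu=0$ as well.

\begin{lemma}\label{basic}
Let $\sL$ be $\kappa$-close to $\sigma\in[-4L,4L]$ on $I$, with $\kappa$ sufficiently small. Consider one of the cases
$$
\text{\rm(a) }\Pi=\beta;\qquad \text{\rm(b) }\sigma=\lam_j,\ \Pi=l_j\sB;\qquad \text{\rm(c) }\min_j|\sigma-\lam_j|\ge\rho/2,\ \Pi=0 .
$$
If $v\in H^1_{\rm loc}$, $\sL v=F$ and $\omega\in C_c^\infty(I)$, then
\be\label{star}
\|\omega v\|+\|\omega\beta v_s\|\le C\bigl(\|\omega F_1\|_{H^1}+\|\omega F_0\|+\|\omega\Pi v\|+\|\omega_s\beta v\|\bigr).
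\ee
In case {\rm(c)} only, $C$ and the threshold for $\kappa$ depend on $\rho$.
\end{lemma}

\begin{proof}
Since $\sL(\omega v)=\omega F+\omega_s\sB v$, it is enough to treat compactly supported $v$, with $\omega=1$. Let $\Pi_0$ be $\Pi$ with $\sB$ replaced by $B(0)$. In each case $\ker S(0,\sigma)\cap\ker\Pi_0=\{0\}$; this is where $B(0)r_j\ne0$ is used. By compactness in $(\sigma,\nu)$,
\be\label{inj}
|w|\le C\bigl(|S(0,\sigma)w|+|\Pi_0w|\bigr),\qquad w\in\mathbb C^N.
\ee
Under (MP), (\ref{symbol}), (\ref{inj}) and the invertibility of $B(0)$ give
$$
(1+|\xi|)|w|\le C\bigl(|(i\xi B(0)-S(0,\sigma))w|+|\Pi_0w|\bigr).
$$
We apply Plancherel's theorem and absorb the error $C\kappa\|v\|_{H^1}$.

Under (KS), put $X=\|v\|+\|\beta v_s\|$ and $Y=\|F_1\|_{H^1}+\|F_0\|$. Multiplying the equation by $v_s$ gives
$$
\int v_s\cdot\sB v_s+v_s\cdot\sB_sv+\tfrac12\,v\cdot\sS_sv=\int\beta v_s\cdot F_0-v\cdot(F_1)_s .
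$$
As $\sB_s=\beta\sB_s$, it follows that $\|\beta v_s\|^2\le C(XY+\kappa X^2)$. The equation also gives $\|\sS v\|\le C(Y+\|\beta v_s\|+\kappa X)$. By (\ref{inj}), $X\le C(\sqrt{XY}+\sqrt\kappa X+Y+\|\Pi v\|)$, and the claim follows.
\end{proof}

\begin{lemma}\label{conseq}
In the setting of Lemma~\ref{basic} there is $\gamma>0$, depending on $\rho$ only in case {\rm(c)}, such that the following holds.
\begin{enumerate}
\item If $I$ is a finite union of cells and $J_n\subset I$ is not an end cell, then
\be\label{cell}
|v|_n+|\beta v_s|_n\le C\sum_{i\in I}e^{-\gamma|n-i|}\bigl([F]_i+|\Pi v|_i\bigr)+C\sum_{i\in\del I}e^{-\gamma|n-i|}|v|_i .
\ee
\item If $I=\RR$, $\sigma=\lam_j$, and $v$ has polynomial growth, then for all $n$ and $s_0$,
\be\label{harnack}
|v|_n\le Ce^{\gamma|n-s_0|}\Bigl(|l_j\sB v(s_0)|+\sum_ie^{-\gamma|i-s_0|}[F]_i\Bigr).
\ee
\item If $[n-1,n+2]\subset I$, $v\in H^2_{\rm loc}$, and $|\sB_{ss}|_i+|\sS_{ss}|_i\le\kappa$ for $|i-n|\le1$, then
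\be\label{regul}
|v|_{n,1}\le C\sum_{|i-n|\le1}\bigl(|v|_i+[F]_i+[F_s]_i\bigr).
\ee
\end{enumerate}
\end{lemma}

\begin{proof}
For (\ref{cell}), take $\omega=\chi e^{-\gamma\langle s-n\rangle}$ in (\ref{star}), where the cut-off $\chi$ equals $1$ on all cells of $I$ but the end cells. The term $C\gamma\|\omega v\|$ is absorbed for small $\gamma$.

For (\ref{harnack}), let $\chi\to1$ in case (b). With $\omega=e^{-\gamma\langle s-s_0\rangle}$ and $p=l_j\sB v$, we obtain $\|\omega v\|\le C\|\omega p\|+C\sum_ie^{-\gamma|i-s_0|}[F]_i$. We have $\omega(s)\le Ce^{-\gamma|s-s'|}\omega(s')$ for $s'$ between $s_0$ and $s$, so Young's inequality gives $\|\omega p\|\le C(|p(s_0)|+\|\omega p_s\|)$. Finally $p_s=l_j\sS v+l_jF$ and $|l_j\sS|\le C\kappa$, so the term containing $v$ is absorbed.

For (\ref{regul}), take cut-offs $\omega_0,\omega_1$ supported in $(n-1,n+2)$, with $\omega_1=1$ on $J_n$ and $\omega_0=1$ on the support of $\omega_1$. Case (a) bounds $\|\omega_0\beta v_s\|$. Apply case (a) again, with $\omega_1$, to
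\be\label{diff}
\sL v_s=F_s+\sS_sv-(\sB_sv)_s .
\ee
The only terms not already controlled are
\be\label{new}
C\kappa\|\omega_1v_s\|+C\bigl\|\omega_1(|\sB_{ss}|+|\sS_{ss}|)\,|v|\bigr\|.
\ee
The second is at most $C\kappa\|\omega_1v\|_{H^1}$ by Sobolev's inequality, so both are absorbed.
\end{proof}

For a profile and $|\eps n|\le3L$, we claim that
\be\label{regV}
|V|_{n,1}\le C\sum_{|i-n|\le1}\bigl(|V|_i+|G|_{i,1}\bigr)\le C\delta,\qquad \|V\|_{H^2(J_n)}\le C\delta\ \text{ if }G=0 .
\ee
Indeed, $\LL$ is $C\delta$-close to $\eps n$ near $J_n$, and $(|B_{ss}|+|S_{ss}|)|V|\le C\delta(|V_s|+|V|)$. So (\ref{new}) is again absorbed. This proves the first bound and also controls $\beta V_{ss}$. If $G=0$, differentiate (\ref{diff}) once more. The new source satisfies
$$
|F_1|+|(F_1)_s|+|F_0|\le C\bigl(\delta|V_{ss}|+|V_s|^2+|V_s|+|V|\bigr).
$$
For a third cut-off $\omega_2$ we have $\|\omega_2|V_s|^2\|\le C\delta\|\omega_2V_s\|_{H^1}$. Case (a) then gives the second bound.

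\subsection{Wave measures and total variation}

Let $I_j(\theta)$ be the union of the cells contained in $\{|\eps s-\lam_j|\le\theta\rho\}$, and let $I_j:=I_j(3)$. Put $T:=\sum_{n\in\mathbb Z}|V|_n$. This is finite by Lemma~\ref{far}, and $TV(U)\le T$. The symbol $\EE$ denotes any bound of the form
$$
\EE=C_\rho\,e^{-c_\rho/\eps}\,T+C_\eps\eta .
$$
Note that it absorbs powers of $1/\eps$.

\begin{theorem}\label{waves}
For every profile and every $j$ there are $\tau_j\in\RR$ and a solution $\varphi_j=p_jR_j$ of $\LL\varphi_j=0$ on $I_j$, with $p_j>0$ scalar, such that, with $\mu_j:=(\log p_j)_s$,
\begin{gather}
\int_{I_j}p_j=1,\qquad l_jBR_j=1,\qquad|\mu_j|\le C\rho,\qquad|R_j-\hatr_j|\le C\sqrt\rho,\label{mode}\\
\sum_{I_j}|(R_j)_s|_n\le C\rho,\label{Rs}\\
V=\tau_j\varphi_j+W_j\ \text{ on }I_j,\qquad\sum_{I_j}|W_j|_{n,1}\le\EE.\label{dec}
\end{gather}
Moreover,
\be\label{apriori}
T+\sup|V|+\sum_j|\tau_j|\le C|u_r-u_l|+C_\eps\eta .
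\ee
\end{theorem}

\begin{proof}
{\sl Step 1: between the waves.} Let $|\eps n|\le3L$, with $J_n$ outside $\bigcup_jI_j(1)$. Apply (\ref{cell}) in case (c), with $\sigma=\eps n$, on the window $|i-n|\le\rho'/\eps$. Here $\rho'\le\rho/2$ is small depending on $\rho$. This gives $|V|_n+|\beta V_s|_n\le\EE$. Together with (\ref{regV}) and Lemma~\ref{far}, we get
\be\label{gap}
\sum_{J_n\not\subset\bigcup I_j(1)}|V|_n\le\EE,\qquad \int_{|s|\ge L/\eps}e^{2(|s|-L/\eps)}\eps|s|\,|V|^2\le\EE^2,
\ee
and $|V|_{n,1}\le\EE$ on the cells with $|\eps n|\le3L$ outside $\bigcup_jI_j(5/4)$.

{\sl Step 2: the wave measure.} Fix $j$ and drop it from $\varphi,p,R,\mu,\tau,W$. Let $\chi$ equal $1$ on $I_j(6)$ and decrease to $0$ across the two adjacent cells. Define
$$
\sB=B(0)+\chi\,(B-B(0)),\qquad \sS=S(0,\lam_j)+\chi\,(S-S(0,\lam_j)).
$$
By (\ref{regV}), Lemma~\ref{conseq} applies to this operator $\sL$ on $\RR$, with $\sigma=\lam_j$ and $\kappa=C\rho$.

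Outside a compact set, $\sL\varphi=0$ reads $\varphi_s=B(0)^{-1}S(0,\lam_j)\varphi$, and this matrix is singular. Hence the spaces of solutions with polynomial growth at $+\infty$ and at $-\infty$ have dimensions adding up to at least $N+1$. Take $\varphi\ne0$ in their intersection.

By (\ref{harnack}), $p:=l_j\sB\varphi$ never vanishes. Normalize $\varphi$ so that $\int_{I_j}p=1$, and set $R=\varphi/p$. By (\ref{harnack}) and (\ref{regul}), $\|\varphi\|_{H^1(s_0-1,s_0+1)}\le Cp(s_0)$ for all $s_0$. Thus $|R|\le C$, $\mu=l_j\sS R=O(\rho)$, and $|R|_{n,1}\le C$.

The function $v=\varphi-p(s_0)\hatr_j$ satisfies $[\sL v]_i+|l_j\sB v(s_0)|\le C\rho\,p(s_0)$. By (\ref{harnack}), its $L^2$ norm near $s_0$ is at most $C\rho\,p(s_0)$. Interpolation with the $H^1$ bound completes the proof of (\ref{mode}).

{\sl Step 3: the remainder.} Let $s_0=\lam_j/\eps$, and choose $\tau$ so that $W=V-\tau\varphi$ satisfies $l_jBW(s_0)=0$. Since $|V(s_0)|\le C(T+\eta)$ and $|\mu|\le C\rho$, we have $|W|_n\le C(T+\eta)e^{C\rho^2/\eps}$ on $I_j(6)$. Let $\tilde\chi$ be a cut-off like $\chi$, but for $I_j(5)$. Apply (\ref{harnack}) to $\tilde\chi W$, whose source is $\tilde\chi\beta G+\tilde\chi_sBW$. On $I_j(4)$ we find
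$$
|W|_n\le Ce^{4\gamma\rho/\eps}\bigl(e^{(C\rho^2-5\gamma\rho)/\eps}(T+\eta)+\eta\bigr).
$$
Since $\gamma$ does not depend on $\rho$, the right side is of the form $\EE$ when $\rho$ is small. Now (\ref{regul}) gives (\ref{dec}).

{\sl Step 4: total variation.} By (\ref{mode}), (\ref{dec}) and (\ref{gap}),
$$
u_r-u_l=\int V=\sum_j\tau_j\bigl(\hatr_j+O(\sqrt\rho)\bigr)+O(\EE),\qquad T\le C\sum_j|\tau_j|+\EE .
$$
The $\hatr_j$ form a basis, so $T+\sum|\tau_j|\le C|u_r-u_l|+\EE$. We absorb the part of $\EE$ containing $T$. Also $\sup|V|\le C(T+\eta)$, by (\ref{regV}) and Lemma~\ref{far}. This proves (\ref{apriori}). In particular $T\le C\delta$.

{\sl Step 5: the variation of $R$.} We have
\be\label{riccati}
(\sB R)_s+\mu\sB R=\sS R,
\ee
and therefore $\sL R_s=\sS_sR-(\sB_sR)_s-(\mu\sB R)_s$. Moreover $l_j\sB R_s=-l_j\sB_sR$ and $|\mu_s|\le C|\sS_s|+C\rho|R_s|$. It follows that
$$
[\sL R_s]_n+|l_j\sB R_s|_n\le C\bigl(|\sB_s|_{n,1}+|\sS_s|_{n,1}\bigr)+C\rho|R_s|_n .
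$$
The sum over $n$ of the first term on the right is at most $C(\rho+T+\eta)\le C\rho$. Summing (\ref{cell}), case (b), over a large interval $I$ gives $\sum_I|R_s|_n\le C\rho+C\sum_{\del I}|R_s|_n$. The right side is bounded independently of $I$, so $|R_s|_n\to0$ as $|n|\to\infty$. Letting $I$ exhaust $\RR$ yields (\ref{Rs}).
\end{proof}

\subsection{The linearized problem}

Write $DB[z]$ and $DS[z]$ for derivatives with respect to $u$ in the direction $z$, and set $\QQ z:=(DB[z]V)_s-DS[z]V$. Differentiate a family of profiles with respect to a parameter, {\sl at fixed $y$}. The derivative $z$ satisfies
\be\label{lin}
\LL z_s+\QQ z=-\alpha\,(BV)_s+\beta\widetilde G,
\ee
where $\alpha$ is the derivative of $\log\eps$ and $\widetilde G$ that of $G$. We allow $\alpha\ne0$ only when $G=0$. Put $\tilde\eta=\|e^{\langle s\rangle}\widetilde G\|_{H^1}$.

\begin{theorem}\label{stab}
Every solution of (\ref{lin}) has limits $z_l,z_r$ at $\mp\infty$, and
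$$
\eps\int_{|s|\le L/\eps}|z|\,ds+\sup_{|s|\ge L/\eps}|z|\le C\bigl(|z_l|+|z_r|+\sqrt\eps\,|\alpha|\,|u_r-u_l|\bigr)+C_\eps\tilde\eta .
$$
\end{theorem}

\begin{proof}
Let
$$
M:=\max_{|\eps n|\le3L}|z|_{n,1},\qquad \Delta:=\eps^2M+\sqrt\eps\,|\alpha|\,|u_r-u_l|+C_\eps\tilde\eta,
$$
with $C_\eps$ large. By (\ref{apriori}) we may assume that every bound $\EE$ below satisfies $\EE\le\eps^3$ and $|\alpha|\EE\le\Delta$. For $|\eps n|\le3L$ we will use the product estimate $[\QQ z]_n\le C|V|_{n,1}|z|_{n,1}$.

{\sl Step 1: between the waves.} Apply (\ref{cell}), case (c), to $z_s$ on the windows used for (\ref{gap}). On cells with $|\eps n|\le2L$ outside $\bigcup I_j(2)$, this gives
$$
|z_s|_n+|\beta z_{ss}|_n\le\EE(M+|\alpha|)+C_\rho e^{-c_\rho/\eps}M+C_\rho\tilde\eta.
$$
For $s\ge s_0=L/\eps$, the function $q=z_s+B^{-1}DB[z]V+\alpha V$ satisfies $|\LL q|\le C\eps s(|z|+|\alpha|)|V|+|\widetilde G|$. Lemma~\ref{far} and (\ref{gap}) give, for every $s_1>s_0$,
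\be\label{ztail}
\|e^{s-s_0}z_s\|_{L^2(s_0,s_1)}\le C\Delta+\EE\sup_{[s_0,s_1]}|z-z(s_0)| ,
\ee
and the last term is absorbed. The same holds for $s\le-L/\eps$. Hence $z_l,z_r$ exist and, writing $I_j=[s_-,s_+]$,
\be\label{zgap}
\sum_{J_n\not\subset\bigcup I_i(2)}|z_s|_n+|\beta z_s(s_\pm)|\le C\Delta .
\ee
Let $Z$ be the supremum of $|z|$ outside the interiors of $I_1,\ldots,I_N$.

{\sl Step 2: shifting the wave.} Fix $j$ and drop the index as before. On $I_j$ define a scalar $a$ and a vector $h$ by
$$
a_s=l_jBz_s+(l_jB_sR)\,a,\qquad a(s_-)=0,\qquad h=z-aR .
$$
Since $l_jBR=1$, this choice ensures that $l_jBh_s=0$. Set
$$
\zeta=a/p,\qquad m=p\,(\zeta_s+\alpha\tau)=a_s-\mu a+\alpha\tau p .
$$
Let $\{B\}:=DB[R]V-DB[V]R$, and define $\{S\}$ in the same way. As $V-W$ is parallel to $R$, we may replace $V$ by $W$ in both expressions. From $(B\varphi)_s=S\varphi$ we get
$$
B(aR)_s+DB[aR]V=p\,\zeta_sBR+aSR+a\{B\}.
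$$
Differentiating and using $S_s=DS[V]-\eps E$,
$$
\LL\bigl((aR)_s\bigr)+\QQ(aR)=(p\,\zeta_sBR)_s-\eps aER+(a\{B\})_s-a\{S\}.
$$
Therefore (\ref{lin}) becomes
\begin{gather}
\LL h_s=-(mBR)_s+\eps aER+F,\label{heq}\\
F:=-\QQ h-(a\{B\})_s+a\{S\}-\alpha(BW)_s+\beta\widetilde G.\notag
\end{gather}
Multiplying by $l_j$ gives the scalar equation
\be\label{meq}
m_s-\eps\,d\,p\,\zeta=k,\qquad d:=l_jER\ge c,\qquad k:=l_jF+l_jSh_s .
\ee

Introduce
$$
X=\sum_{I_j}|h_s|_n,\qquad Y=\sup_{I_j}|m|+\sum_{I_j}\bigl(|m_s|_n+\eps|a|_{n,1}\bigr),\qquad \Theta=\rho\,(X+Y+Z)+\Delta .
$$
We have $\sup|h|\le Z+X$, $\sum_{I_j}|V|_{n,1}\le C\delta$, $\sum_{I_j}|W|_{n,1}\le\EE\le\rho\eps$, and $|l_jS|\le C\rho$. Hence
\be\label{src}
\sum_{I_j}\bigl([F]_n+|k|_n\bigr)\le C\Theta .
\ee
On the end cells of $I_j$, (\ref{zgap}) and $aR=z-h$ give $|a|\le C(X+Z+\Delta)$. There we also have $|a_s|\le C|\beta z_s|+C\rho|a|$ and $|\alpha\tau p|=|\alpha\,l_jB(V-W)|\le|\alpha|\EE$. With (\ref{Rs}) and (\ref{zgap}), this yields
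\be\label{ends}
|m(s_-)|+|m(s_+)|+\sum_{\del I_j}|h_s|_n\le C\Theta .
\ee

{\sl Step 3: the scalar equation.} Let $\zeta^0$ minimize $\int_{I_j}p\,\bigl((\zeta_s+\alpha\tau)^2+\eps d\zeta^2\bigr)$ over $H^1(I_j)$. Comparison with the zero function gives $\eps\int dp\,(\zeta^0)^2\le\alpha^2\tau^2$. Since $\int p=1$, the Cauchy--Schwarz inequality gives
$$
\eps\int_{I_j}p\,|\zeta^0|\le C\sqrt\eps\,|\alpha\tau|\le C\Delta .
$$
By the Euler--Lagrange equation and its natural boundary conditions, $\zeta^1=\zeta-\zeta^0$ solves
$$
(p\,\zeta^1_s)_s-\eps\,d\,p\,\zeta^1=k,\qquad p\,\zeta^1_s=m\ \text{ at }s_\pm .
$$
Multiply by $\zeta^1/\sqrt{(\zeta^1)^2+\theta^2}$, integrate by parts and let $\theta\to0$. This gives $\eps\int dp\,|\zeta^1|\le\int|k|+|m(s_-)|+|m(s_+)|$. So $\eps\int_{I_j}|a|\le C\Theta$, and integrating (\ref{meq}) gives $\sup|m|\le C\Theta$.

Next, $a_s=\mu a+m-\alpha\tau p$ implies $|a|_{n,1}\le C\int_{J_n}(|a|+|\alpha\tau|p)+C\sup|m|$. There are at most $6\rho/\eps$ cells in $I_j$, so $\eps\sum|a|_{n,1}\le C\Theta$. Using (\ref{meq}) once more, we conclude that $Y\le C\Theta$.

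{\sl Step 4: the remainder $h$.} By (\ref{Rs}), $\sum_{I_j}\bigl([(mBR)_s]_n+[\eps aER]_n\bigr)\le CY$. Apply (\ref{cell}), case (b), to (\ref{heq}), noting that $\Pi h_s=0$. With (\ref{src}) and (\ref{ends}) we obtain $X\le CY+C\Theta\le C\Theta$. For small $\rho$ it follows that
\be\label{XY}
X+Y\le C(\rho Z+\Delta).
\ee

{\sl Step 5: matching.} Put $a_j=a(s_+)$, so that $|a_j|\le C(Z+\Delta)$. By (\ref{mode}) and (\ref{XY}),
$$
z(s_+)-z(s_-)=a_j\hatr_j+O(\sqrt\rho\,Z+\Delta).
$$
Adding over $j$ and using (\ref{zgap}) gives $z_r-z_l=\sum_ja_j\hatr_j+O(\sqrt\rho\,Z+\Delta)$. Hence
$$
Z\le|z_l|+C\sum_j|a_j|+C(\sqrt\rho\,Z+\Delta)\le C\bigl(|z_l|+|z_r|+\sqrt\rho\,Z+\Delta\bigr).
$$
From $z=aR+h$, (\ref{zgap}) and (\ref{XY}), we also have $M\le C(Z+\Delta)/\eps$ and $\eps\int_{|s|\le L/\eps}|z|\le C(Z+\Delta)$. The terms $\sqrt\rho\,Z$ and $\eps^2M$ can thus be absorbed, and the theorem follows.
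\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{s:proof}

{\sl Invertible diffusion.} Take $G=0$, and assume (MP), or (KS) with $\nu>0$ fixed. Then (\ref{profile}) is a regular differential equation. Let $\mathcal O$ be the set of $(U(0),V(0),\eps)\in\RR^{2N}\times(0,\eps_0)$ which generate a profile, and define $\Psi$ on $\mathcal O$ by $\Psi=(u_l,u_r,\eps)$.

By Lemma~\ref{far}, a solution for which $V(s_0)$ is very small at some large $s_0$ stays close to $(U(s_0),0)$ afterwards and converges exponentially. The same holds at $-\infty$. So $\mathcal O$ is open and $\Psi$ is continuous. By (\ref{ztail}), the derivatives with respect to the parameters converge at infinity, locally uniformly on $\mathcal O$. So $\Psi$ is $C^1$. By Theorem~\ref{stab}, $D\Psi$ is injective, hence $\Psi$ is a local diffeomorphism.

Choose $\delta_1\ll\delta_0\ll\delta$ and let $\Omega=\BB_{\delta_1}\times\BB_{\delta_1}\times(0,\eps_0)$. By (\ref{apriori}), profiles in $\Psi^{-1}(\Omega)$ satisfy $|U|+|V|\le C\delta_1\le\delta_0$. A limit of their Cauchy data, with $\eps$ in a compact subset of $(0,\eps_0)$, therefore lies in $\mathcal O$. Thus $\Psi:\Psi^{-1}(\Omega)\to\Omega$ is a proper local diffeomorphism, and hence a finite covering of the connected set $\Omega$. By (\ref{apriori}), the fibre over $(0,0,\eps)$ contains only the zero profile. So this map is a diffeomorphism.

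This proves existence, uniqueness among profiles, and (\ref{TV}). Integrating Theorem~\ref{stab} along a segment of data gives (\ref{Lip}). With the data fixed and $\alpha=1/\eps$, it gives $\|\del_\eps u_\eps\|_{L^1(-L,L)}\le C|u_r-u_l|/\sqrt\eps$. Hence
\be\label{cauchy}
\|u_\eps-u_{\eps'}\|_{L^1(-L,L)}\le C\,|u_r-u_l|\,\bigl|\sqrt\eps-\sqrt{\eps'}\bigr| .
\ee
Lemma~\ref{far} gives
\be\label{tail}
|u_\eps(y)-u_r|+|u_\eps(-y)-u_l|\le C|u_r-u_l|\,e^{-(y-L)/\eps},\qquad y\ge L.
\ee
The estimates (\ref{cauchy}) and (\ref{tail}) imply (\ref{rate}).

{\sl Uniqueness under {\rm(MP)}.} Let $U$ be any solution with $|U|\le\delta_0$. On $|\eps s|\le2L$ we have $|(BV)_s|\le C|BV|$. So for $|\eps s_0|\le L$ and $0<\theta\le1$,
$$
U(s_0+\theta)-U(s_0)=\theta V(s_0)+O\bigl(\theta(\theta+\delta_0)\bigr)|V(s_0)| .
$$
A small fixed $\theta$ gives $|V(s_0)|\le C\delta_0$. This bound extends to $\RR$ by (\ref{lyap}), whose proof under (MP) uses no bound on $V$. Thus $U$ is a profile.

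{\sl Existence under {\rm(KS)}.} Fix $\eps$ and the data, and let $U^\nu$ be the profile just constructed. By (\ref{TV}), (\ref{regV}) and (\ref{tail}), a subsequence converges uniformly as $\nu\to0$. The limit $U$ is a Lipschitz weak solution for $\nu=0$, it has the required end states and bounds, and it is of class $H^3$ on $|\eps s|\le2L$. On $|\eps s|>L$ the block $S_{11}$ is invertible, and the equation reads
\be\label{reduced}
V^1=-S_{11}^{-1}S_{12}V^2,\qquad (bV^2)_s=S_{21}V^1+S_{22}V^2 .
\ee
So $U$ is smooth there.

{\sl Uniqueness under {\rm(KS)}.} Let $U$ be any solution for $\nu=0$ in the class of the theorem. The inequality (\ref{lyap}) remains valid, and shows that $V^2$ has Gaussian decay. By (\ref{reduced}), so do $V$ and its derivatives. Hence, for small $\nu>0$, $U$ is a profile of the regularized system with source
$$
G^\nu=\sqrt\nu\,(V^1_s,0),\qquad \eta=O(\sqrt\nu).
$$
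Repeat the covering argument with $\eps$ fixed and with source $\theta G^\nu$, the parameter $\theta\in(-2,2)$ taking the place of $\eps$. For small $\nu$, (\ref{apriori}) gives $|U|+|V|\le\delta/2$ for all profiles with data in $\BB_{\delta_1}$. The fibre over $(0,0,0)$ is still a single point. We obtain a $C^1$ path of profiles with fixed end states, joining $U^\nu$ at $\theta=0$ to $U$ at $\theta=1$.

Theorem~\ref{stab}, with $\alpha=0$ and $\widetilde G=G^\nu$, now shows that $U^\nu\to U$ in $L^1_{\rm loc}$ as $\nu\to0$. So $U$ is unique. The estimates (\ref{TV}), (\ref{Lip}), (\ref{cauchy}) and (\ref{tail}) are uniform in $\nu$ and pass to the limit. \qed

\subsection{Proof of Theorem~\ref{limit}}

Under (KS) we replace $u_\eps$ by the regularized solution, with $\nu=\nu(\eps)\to0$ so fast that it still converges to $u$. Theorem~\ref{waves} then applies in both cases. We work along a sequence $\eps\to0$ on which $u_\eps\to u$ almost everywhere.

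Multiplying (\ref{riccati}) by $l_j(U)$ gives, on $I_j$,
$$
\mu_j=\frac{l_j(U)ER_j}{l_j(U)BR_j}\,\bigl(\lam_j(U)-\eps s\bigr)+O\bigl(|V|+|(R_j)_s|\bigr).
$$
The quotient is at least $c$, and the error term has bounded integral. Also $p_j\le C$ by (\ref{mode}). Therefore $p_j(s)\le C\exp\bigl(-c\operatorname{dist}(\eps s,[\bLam_j,\Lamb_j])^2/\eps\bigr)$. With (\ref{dec}) and (\ref{gap}), this proves the first assertion.

Let now $E=Dg$ and $A=Df$. By (\ref{TV}), $\eps Bu_\eps'\to0$ in $L^1$, so $u$ is a weak solution. The entropy inequality follows in the same way from
$$
\mathcal F(u_\eps)'-y\,\mathcal U(u_\eps)'=\eps(\psi\cdot Bu_\eps')'-\eps\,(D\psi\,u_\eps')\cdot Bu_\eps' .
$$

Suppose that $u$ jumps from $u_-$ to $u_+$ at $y=\sigma\in[\bLam_j,\Lamb_j]$. From here on $B(0)$ and $\hatr_j$ refer to $\nu=0$. Parametrize the $j$-th Hugoniot curve $w(\theta)$ of $u_-$ by $\theta=l_jB(0)(w-u_-)$, and let $\sigma(\theta)$ be the associated speed. Then $w(\theta)-u_-=\theta(\hatr_j+O(\delta))$ and $u_+=w(\theta_+)$. Changing the signs of $l_j,r_j$ if necessary, we may assume $\theta_+>0$. Since $l_jB(0)R_j>0$, (\ref{dec}) then forces $\tau_j>0$ for small $\eps$.

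Fix $\theta\in(0,\theta_+)$ and $w=w(\theta)$. By the intermediate value theorem there are points $s_\eps$ with $\eps s_\eps\to\sigma$ and $l_jB(0)(U(s_\eps)-w)=0$. By (\ref{regV}), a subsequence of $U(s_\eps+\cdot)$ converges in $C^1_{\rm loc}$ to some $\bar U$ with $\|\bar U\|_{H^3(J_n)}\le C\delta$ for all $n$. By (\ref{dec}), $l_jB(\bar U)\bar U_s\ge0$.

The functions $f(u_\eps)-yg(u_\eps)-\eps Bu_\eps'$ have derivative $-g(u_\eps)$, so they converge locally uniformly. Their limit at $y=\sigma$ is $f(u_-)-\sigma g(u_-)$. Consequently $v=\bar U-w$ satisfies
$$
B(\bar U)v_s=\bar Sv+F,\qquad \bar S=\int_0^1S(w+rv,\sigma)\,dr,\qquad F=(\sigma(\theta)-\sigma)\bigl(g(w)-g(u_-)\bigr).
$$
This is $\sL v=F$ with $\sB=B(\bar U)$ and $\sS=\bar S+\sB_s$, and Lemma~\ref{conseq} applies. From (\ref{harnack}), (\ref{regul}) and $l_jB(0)v(0)=0$ we get $|v(0)|\le C\delta|v(0)|+C|F|$. So $|v(0)|\le C|F|$, and
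$$
0\le l_j\sB v_s(0)=l_jF+O(\rho)|F|=(\sigma(\theta)-\sigma)\,\theta\,\bigl(l_jE(0)\hatr_j+O(\rho)\bigr).
$$
The last factor is positive. Hence $\sigma(\theta)\ge\sigma$. \qed

\section{Examples and generalizations}

{\sl Gas dynamics.} Consider the Navier--Stokes--Fourier equations with density $\varrho>0$, velocity $\mathsf v$, temperature $\vartheta>0$, and positive viscosity $\mathsf m$ and conductivity $\mathsf k$. Assume that pressure and internal energy satisfy $\mathsf p_\varrho>0$ and $\mathsf e_\vartheta>0$. In the entropy variables, the last two of which are $\mathsf v/\vartheta$ and $-1/\vartheta$, the system is symmetric \cite{KS}, with
$$
b=\begin{pmatrix}\mathsf m\vartheta&\mathsf m\vartheta\mathsf v\\ \mathsf m\vartheta\mathsf v&\mathsf m\vartheta\mathsf v^2+\mathsf k\vartheta^2\end{pmatrix}>0 .
$$
The kernel of $B$ consists of pure density variations, and these are not characteristic directions because $\mathsf p_\varrho>0$. Thus (KS) holds. Both theorems apply near any such state, in Eulerian coordinates and with no convexity assumption on the pressure.

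{\sl The rate is optimal.} For $N=1$, $E=B=1$ and $A=0$, the derivative $u_\eps'$ is a Gaussian of variance $\eps$, and $\|u_\eps-u\|_{L^1}=\sqrt{2\eps/\pi}\,|u_r-u_l|$.

{\sl Positivity of $B$ is not enough.} Take
$$
E=\Id,\qquad A=\begin{pmatrix}-1&1\\-2&2\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\0&3\end{pmatrix}.
$$
Then $\lam_1=0$, $\lam_2=1$, $r_1=(1,1)^T$, $l_1=(2,-1)$, and $l_1Br_1=-1$. If $u_\eps$ solves (\ref{ode}), the Fourier transform $\widehat v$ of $u_\eps'$ satisfies $\widehat v\,'=-(iA+\eps\xi B)\widehat v$ and $\widehat v(0)=u_r-u_l$. So $w(k)=e^{iAk/\sqrt\eps}\,\widehat v(k/\sqrt\eps)$ solves
$$
w'=-k\,e^{iAk/\sqrt\eps}Be^{-iAk/\sqrt\eps}\,w .
$$
The coefficient is locally bounded and converges weakly to $-k\sum_j(l_jBr_j)\,r_jl_j$. Hence $l_1w(k)\to e^{k^2/2}\,l_1(u_r-u_l)$ for every $k$. Since $|l_1w(k)|\le|l_1|\,TV(u_\eps)$, the total variation tends to infinity whenever $l_1(u_r-u_l)\ne0$.

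Likewise, the condition $B(0)r_j\ne0$ cannot be dropped from (KS). If the coefficients are constant and $Br_j=0$, then $(\lam_j-y)\,r_j\cdot Eu'=0$. So (\ref{ode}) has no $H^1_{\rm loc}$ solution unless $r_j\cdot E(u_r-u_l)=0$. These examples show that a condition linking $A$ and $B$ is needed; we do not claim that (MP) itself is necessary.

{\sl Bounded intervals.} For $|y|\ge4L$ the only estimates used are those of Lemma~\ref{far}, which hold on intervals of any length. The results therefore remain true when the data are imposed at $y=\pm L'$, for any $L'\ge4L$, rather than at infinity. Boundaries lying inside the wave fan, and the regularization without the factor $t$, are not treated here.

\end{document}
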